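\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\mathbf e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\vcan}{v_{\mathrm{can}}}
\newcommand{\tame}{\mathrm{tame}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
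\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Jumps of abelian varieties and tame monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a Henselian discretely valued field with algebraically closed residue field of characteristic $p>0$. The canonical valuation of Kaya--Maex--Waeterschoot, which computes Edixhoven's jumps for Jacobians, extends to $A$. We collect its values for $A$ and $A^\vee$ in a polynomial $P_A$ of degree $2g$. With no hypothesis on ramification, we prove that $P_A$ is the characteristic polynomial of tame monodromy times a factor $Q(t^p)/Q(t)$. It follows that the jumps are rational, with denominators $O_p(p^{2g/(p-1)})$. Twists of supersingular abelian varieties show that this order of growth is optimal.
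\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup and motivation}
Let $K$ be a Henselian discretely valued field with uniformiser $\varpi$ and algebraically closed residue field $k$ of characteristic $p>0$. For $N$ prime to $p$, put $K(N)=K(\varpi_N)$ with $\varpi_N^N=\varpi$. Let $A$ be an abelian $K$-variety of dimension $g$, and let $\mathscr A_N$ be its N\'eron model over $K(N)$. The inclusion $\Lie\mathscr A_1\otimes\cO_{K(N)}\subset\Lie\mathscr A_N$ has elementary divisors with exponents $c_1(N)\le\dots\le c_g(N)$. Edixhoven's \emph{jumps} \cite{Edi} are the real numbers $j_i=\lim_N c_i(N)/N\in[0,1]$.

If $A$ is tamely ramified, the numbers $\e(j_i)=\exp(2\pi\mathrm i j_i)$ are monodromy eigenvalues \cite{HNb}. Much less is known under wild ramification. For the Jacobian of a curve of index one, the jumps are rational and can be read off from a regular model \cite{HN16,EHN}. The main theorem of Kaya--Maex--Waeterschoot \cite{KMW} computes them from a canonical valuation on differential forms. More recently, Overkamp--Vanni \cite{OV} proved rationality for unirational groups and for abelian varieties with potentially totally multiplicative reduction. Our aim is an exact relation between jumps and monodromy that holds for every abelian variety.

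\subsection{Canonical valuation}
Put $V=H^0(A,\Omega^1_{A/K})$. For $\omega\in V$ let
\[
v_N(\omega)=\tfrac1N\sup\{u\in\Z:\ \omega\in\varpi_N^u\Lie(\mathscr A_N)^\vee\},\qquad \vcan(\omega)=\lim_N v_N(\omega).
\]
For the Jacobian of a curve of index one this is the valuation $v$ of \cite{KMW}, because the description of the N\'eron lattices in \cite[\S2]{KMW} gives $v_N=\lceil Nv\rceil/N$. Write $\Gr^\rho V=V^{\ge\rho}/V^{>\rho}$ for the graded pieces. It is formal that $\dim_k\Gr^{-x}V$ is the number of jumps congruent to $x$ modulo $\Z$ (Lemma~\ref{lem:jumps}). The problem is to say what these dimensions are.

\subsection{Main result}
Let $j_1^\vee,\dots,j_g^\vee$ be the jumps of the dual variety $A^\vee$. Let $I^w$ be the wild inertia group of $K$, let $\sigma$ be a topological generator of tame inertia, and let $\ell\neq p$ be a prime. Define
\[
P_A(t)=\prod_{i=1}^g\bigl(t-\e(j_i)\bigr)\bigl(t-\e(-j_i^\vee)\bigr),\qquad
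P_A^{\tame}(t)=\det\bigl(t-\sigma\mid (V_\ell A)^{I^w}\bigr).
\]
The second polynomial is a product of cyclotomic polynomials, independent of $\ell$ and $\sigma$.

\begin{theorem}\label{thm:main}
For every abelian $K$-variety $A$ there is a unique monic polynomial $Q_A\in\mathbb C[t]$ such that
\[
P_A(t)\,Q_A(t)=P_A^{\tame}(t)\,Q_A(t^p).
\]
All roots of $Q_A$ are roots of unity.
\end{theorem}

\begin{corollary}\label{cor:main}
The jumps of $A$ are rational numbers in $[0,1)$, and $c_i(N)=\lfloor Nj_i\rfloor$ for all $N$ prime to $p$. The valuation $\vcan$ is discrete with rational values, and $V^{>-1}=\Lie(\mathscr A_1)^\vee$. If the denominator of a jump $j$ is prime to $p$, then $\e(j)$ is a root of $P_A^{\tame}$.
\end{corollary}

This provides a valuation with the lattice and graded dimensions asked for in \cite[\S1]{KMW}. For abelian varieties it also gives the left continuity of Edixhoven's filtration, which is left open in \cite[\S2.1]{OV}. The main application of Theorem~\ref{thm:main} is to determine how large the denominators can be.

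\begin{theorem}\label{thm:den}
\leavevmode
\begin{enumerate}
\item Let $p^am$, with $p\nmid m$, be the denominator of a jump of $A$. Let $f$ be the order of $p$ in $(\Z/m)^\times$. Then
\[
\varphi(m)+(p-1)a\le 2g,\qquad\text{or else}\qquad a\ge1\ \text{ and }\ (p-1)(a-1+f)\le 2g.
\]
In particular $p^am\le C_p\,p^{2g/(p-1)}$, where $C_p$ depends only on $p$.
\item Let $K=k(\!(\varpi)\!)$ and $g=(p-1)b$ with $b\ge1$. Some abelian $K$-variety of dimension $g$ has a jump with denominator $p(p^b+1)$, so that $(p-1)(a-1+f)=2g$. If $b\ge2$, some abelian $K$-variety of dimension $g$ has a jump with denominator at least $p^{2b-3}$.
\end{enumerate}
Hence, for fixed $p$, the largest denominator occurring in dimension $g$ has order of magnitude $p^{2g/(p-1)}$.
\end{theorem}

\begin{remark}
Let $A$ be the Jacobian of a curve of index one, with an snc model whose special fibre is $\sum N_iE_i$. By \cite{HN16}, the jumps are those of a Jacobian over $\mathbb C(\!(t)\!)$ with the same combinatorial data, and $P_A=(t-1)^2\prod(t^{N_i}-1)^{-\chi(E_i^\circ)}$. Replacing each $N_i$ by its prime-to-$p$ part gives $P_A^{\tame}$. So in this case the identity of Theorem~\ref{thm:main} can be seen from known formulas, and $P_A\in\Z[t]$. Theorem~\ref{thm:den}(b) shows that integrality fails in general: for $p=2$ and $g=4$, the polynomial $P_A$ has degree $8$ and can have a root of order $34$.
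\end{remark}

\begin{question}
Which polynomials occur as $Q_A$? We do not determine this. In particular, our examples have $a=1$ and equal characteristic, and we do not know whether Theorem~\ref{thm:den}(a) is sharp for every $a$.
\end{question}

\subsection{Outline of the proof}
Theorem~\ref{thm:main} amounts to the vanishing of certain Fourier coefficients $\varepsilon(A)$, which are bounded in terms of $g$ alone. Given a power $q$ of $p$, we pass to a very large tame extension $F$ of $K$ and construct a cyclic extension $L'/F$ of degree $q$ with $\varepsilon(A_{L'})=q\,\varepsilon(A_F)$. Boundedness then forces $\varepsilon(A)=0$. To obtain this relation we compare $A$ with a tamely ramified variety, twist both by Galois lattices $Y$, and use local duality to show that the discrepancy depends only on $Y$ modulo a fixed power of $p$.

The comparison of Lie lattices with dimensions of groups of points comes from \cite{Beg,LLR}. Overkamp--Suzuki \cite{OS} combined it with the duality of \cite{Suz} to study base change conductors, and we use an equivariant form of their method. The change of lattice in Lemma~\ref{lem:lattice} is in the spirit of Ribet's lemma \cite{Rib}.

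\begin{example}
Let $p=2$ and $K=k(\!(\varpi)\!)$. The elliptic curve $y^2+y=x^3+\varpi^{-1}$ has type $\mathrm{II}^*$ and jump $5/6$. Here $P_A=t^2-t+1$, $P_A^{\tame}=1$ and $Q_A=t^2+t+1$.
\end{example}

\subsection{Overview of the paper}
Section~\ref{sec:prelim} collects facts on jumps, weighted dimensions and duality. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, Corollary~\ref{cor:main} and Theorem~\ref{thm:den}(a). Section~\ref{sec:ex} constructs the examples of Theorem~\ref{thm:den}(b).

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and assumptions}
Completion changes neither the jumps nor the Galois group, so we assume that $K$ is complete. The group $\mu_N=\operatorname{Gal}(K(N)/K)$ acts by $\zeta\cdot\varpi_N=\zeta\varpi_N$. A vector has \emph{weight} $u\in\Z/N$ if $\zeta$ acts on it by $\zeta^u$.

A \emph{divisor} is a finitely supported function $H\colon\R/\Z\to\Z$. We write $(d^*H)(x)=H(dx)$, and $d_*H$ for the push-forward along $x\mapsto dx$. For a semi-abelian variety $X$, let $J_X$ be the divisor of its jumps modulo $\Z$. Let $\tau_X(x)$ be the multiplicity of $\e(x)$ as an eigenvalue of $\sigma$ on $(V_\ell X)^{I^w}$. For an abelian variety put
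\[
H_A=J_A+(-1)^*J_{A^\vee}.
\]
Thus $H_A$ and $\tau_A$ record the roots of $P_A$ and $P_A^{\tame}$.

Throughout, $n$ denotes an integer prime to $p$. Put
\[
\widehat H(\nu)=\sum_xH(x)\e(\nu x),\qquad \cE_n(H)=\sum_{m\ge0}p^{-m}\widehat H(np^m).
\]
We have $\widehat{p^*H}(n)=0$ and $\widehat{p^*H}(p\nu)=p\widehat H(\nu)$. Therefore
\begin{equation}\label{eq:E}
\cE_n(p^*H)=\cE_n(H),\qquad\text{and clearly}\qquad |\cE_n(H_A)|\le4\dim A.
\end{equation}

\subsection{Jumps of semi-abelian varieties}
Let $X$ be a semi-abelian $K$-variety, with N\'eron lft-model $\mathscr X_N$ over $K(N)$. By \cite[Theorem~4.2]{Edi} and \cite[\S4]{HNa}, we have $\Lie\mathscr X_1=(\Lie\mathscr X_N)^{\mu_N}$. A basis of eigenvectors of $\Lie\mathscr X_N$ therefore has the form $\varpi_N^{-c_i(N)}w_i$, where $(w_i)$ is a basis of $\Lie\mathscr X_1$ and $0\le c_i(N)<N$. In particular the weights of $\Lie\mathscr X_N\otimes k$ are the $-c_i(N)$.

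Take such a basis for $NN'$ and pass to invariants under $\mu_{N'}$. This shows that $(w_i)$ also serves for $N$, and that
\begin{equation}\label{eq:floor}
c_i(N)=\lfloor c_i(NN')/N'\rfloor,\qquad 0\le j_i-c_i(N)/N\le 1/N.
\end{equation}
Part (b) of the next lemma appears in \cite[\S2.2]{OV}, and part (c) for $\Gm$ in \cite{Ove}.

\begin{lemma}\label{lem:jumps}
\leavevmode
\begin{enumerate}
\item The limit $\vcan$ exists and is a $K$-valuation on $V$, and $\dim_k\Gr^{-x}V=J_A(x)$.
\item For $d$ prime to $p$, we have $J_{X_{K(d)}}=d_*J_X$.
\item If $L/K$ is separable of degree $q$ and $X$ is semi-abelian over $L$, then $J_{\Res_{L/K}X}=q^*J_X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The basis dual to $(w_i)$ is orthogonal for both $v_N$ and $v_{NN'}$, and its $v_N$-values are the $-c_i(N)/N$. Hence $0\le v_N-v_{NN'}<1/N$. So the limit exists, and $V^{\ge\rho}$ lies between the lattices $\{v_N\ge\rho+1/N\}$ and $\{v_N\ge\rho\}$. Compare lengths and let $N\to\infty$.

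(b) The integers $c_i(N)$ of $X_{K(d)}$ are the residues modulo $N$ of the integers $c_i(dN)$ of $X$.

(c) Take $N$ prime to $pq$, and let $z$ be an $N$th root of a uniformiser of $L$. Since $\varpi_N/z^q$ is a unit, $z$ has weight $q^{-1}$. N\'eron models commute with Weil restriction. So the relevant lattice has the basis $z^{u-c_i(N)}w_i$ with $0\le u<q$, and these vectors have weights $-(c_i(N)-u+s_uN)/q$, where $s_u$ makes the numerator divisible by $q$. For fixed $i$, the $s_u$ run through all classes modulo $q$. Divide by $N$ and let $N\to\infty$.
\end{proof}

\subsection{Weighted dimensions}
Let $N=p^r-1\ge2|n|$, and define
\[
\theta(u)=\sum_{m=0}^{r-1}\e(-np^mu/N)\qquad(u\in\Z/N).
\]
Then $\theta(pu)=\theta(u)$, $|\theta|\le r$ and $\sum_u\theta(u)=0$. The complex conjugate $\bar\theta$ is the function attached to $-n$.

We use commutative perfect algebraic groups over $k$, that is, quasi-algebraic groups in the sense of \cite{Ser60}. Let $\mathcal C$ be the abelian category of such groups with a $\mu_N$-action, modulo the Serre subcategory of groups whose identity component is semi-abelian. In $\mathcal C$, a group $M$ is isomorphic to its maximal connected unipotent subgroup $U$. In particular, integers prime to $p$ are invertible in $\mathcal C$. The idempotents of $\Z_p[\mu_N]$ give a decomposition $U=\prod U_O$, indexed by the orbits $O$ of multiplication by $p$ on $\Z/N$. We put
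\[
\dim_\theta M=\sum_O\theta(O)\dim U_O.
\]
This is additive in exact sequences. The Serre dual $M^*=\Ext^1(U,\Q/\Z)$ defines an exact contravariant functor on $\mathcal C$, and $\dim_\theta M^*=\dim_{\bar\theta}M$. For a $\mu_N$-equivariant $\cO_{K(N)}$-module of finite length, $\ell_\theta$ denotes the sum of $\theta$ over the weights of a composition series.

Let $X$ be semi-abelian and let $\Lambda\subset\Lie X\otimes K(N)$ be a $\mu_N$-stable lattice. Local coordinates identify a neighbourhood of $0$ in $X(K(N))$ with one in $\Lie X\otimes K(N)$. The group law and changes of coordinates are linear to first order. So for $s\gg0$, the lattice $\varpi^s\Lambda$ corresponds to a subgroup $X\langle\varpi^s\Lambda\rangle$ that does not depend on the coordinates. By Greenberg's construction, $X(K(N))/X\langle\varpi^s\Lambda\rangle$ is a perfect group with finitely generated component group. Its $\dim_\theta$ means that of its identity component. For stable lattices $\Lambda'\subset\Lambda$ and $s\gg0$ we have
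\begin{equation}\label{eq:balls}
\dim_\theta\bigl(X\langle\varpi^s\Lambda\rangle/X\langle\varpi^s\Lambda'\rangle\bigr)=\ell_\theta(\Lambda/\Lambda').
\end{equation}
Indeed, we may assume $\varpi_N\Lambda\subset\Lambda'$, and then the quotient is the vector group $\Lambda/\Lambda'$.

Call $\Lambda$ \emph{rational} if it is generated by a lattice in $\Lie X$. In a quotient of two rational lattices all weights occur equally often, so $\ell_\theta$ vanishes on it. Hence
\[
\vol_\theta(X)=\dim_\theta\bigl(X(K(N))/X\langle\varpi^s\Lambda\rangle\bigr)\qquad(\Lambda\text{ rational},\ s\gg0)
\]
is independent of $\Lambda$ and $s$.

\begin{lemma}\label{lem:vol}
As $r\to\infty$, we have $\frac{2\pi\mathrm i n}{N}\vol_\theta(X)\to\cE_n(J_X)-\frac p{p-1}\dim X$. Consequently, if $X$ is abelian,
\[
\frac{2\pi\mathrm i n}{N}\bigl(\vol_\theta(X)-\vol_{\bar\theta}(X^\vee)\bigr)\longrightarrow\cE_n(H_X)-\frac{2p}{p-1}\dim X.
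\]
\end{lemma}

\begin{proof}
Put $\Lambda=\Lie\mathscr X_N$, so that $X(K(N))/X\langle\varpi^s\Lambda\rangle=\mathscr X_N(\cO_{K(N)}/\varpi^s)$. Apart from the special fibre, the graded pieces of its congruence filtration are those of $\Lambda/\varpi^s\Lambda$, and $\ell_\theta(\Lambda/\varpi^s\Lambda)=0$. So this group has $\dim_\theta=O(r)$. Comparing $\Lambda$ with the rational lattice generated by $\Lie\mathscr X_1$ gives
\[
\vol_\theta(X)=\sum_i\sum_{m=0}^{r-1}\sum_{u=1}^{c_i(N)}\e(np^mu/N)+O(r).
\]
For fixed $m$, the innermost sum divided by $N$ tends to $(\e(np^mj_i)-1)/(2\pi\mathrm i np^m)$, by \eqref{eq:floor}. Moreover $np^m/N=np^{m-r}(1+1/N)$ has distance at least $p^{m-r}/2$ from $\Z$, because $p\nmid n$. So the innermost sum has absolute value at most $p^{r-m}\le2Np^{-m}$, and dominated convergence gives the first assertion. Applying it to $n$ and $-n$ gives the second.
\end{proof}

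\subsection{Tame and toric parts}

\begin{lemma}\label{lem:reduce}
\leavevmode
\begin{enumerate}
\item If $A$ has good reduction over some $K(e)$, then $H_A=\tau_A$.
\item For every abelian variety $A$ there is an abelian variety $B$ with potentially good reduction such that $\cE_n(H_A-\tau_A)=\cE_n(H_B-\tau_B)$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compare \cite{HNb}. Let $S$ be the special fibre of $\mathscr A_e$. Here $j_i=c_i(e)/e$. The sequence
\[
0\to(\Lie S)^\vee\to H^1_{\mathrm{dR}}(S)\to\Lie S^\vee\to0
\]
shows that $\mu_e$ acts on $H^1_{\mathrm{dR}}(S)$ with weights $ej_i$ and $-ej_i^\vee$. Since $p\nmid e$, these are also the weights on crystalline cohomology. An automorphism of $S$ has the same characteristic polynomial on crystalline and on $\ell$-adic cohomology, and (a) follows.

(b) Let $0\to T\to X\to X'\to0$ be an exact sequence of semi-abelian varieties with $T$ a torus. It is exact on $K(N)$-points, since $H^1(K(N),T)=0$. For an exact sequence of rational lattices and $s\gg0$, it is also exact on the subgroups $\langle\varpi^s\Lambda\rangle$, by the implicit function theorem. So $\vol_\theta$ is additive, and Lemma~\ref{lem:vol} gives
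\begin{equation}\label{eq:torus}
\cE_n(J_X)=\cE_n(J_T)+\cE_n(J_{X'}).
\end{equation}
Thus, on tori split by a Galois extension with group $G$, the function $\cE_n(J_T-\tau_T)$ factors through the Grothendieck group of $\Z[G]$-lattices. By Swan's theorem \cite{Swa}, this group agrees after tensoring with $\Q$ with that of $\Q[G]$-modules. By Artin induction it is then spanned by permutation lattices. Let $T=\Res_{L/K}\Gm$ with $[L:K]=p^am$ and $p\nmid m$. Then $\tau_T=m^*[0]$, and $J_T=(p^a)^*\tau_T$ by Lemma~\ref{lem:jumps}(c). By \eqref{eq:E}, we conclude that $\cE_n(J_T)=\cE_n(\tau_T)$ for every torus $T$.

By rigid uniformisation, $A$ and $A^\vee$ are quotients by lattices of semi-abelian varieties $X$ and $X'$. Here $X$ is an extension of some $B$ with potentially good reduction by a torus $T$, and $X'$ is an extension of $B^\vee$ by a torus $T'$. The identity components of the formal N\'eron models of $X$ and $A$ agree over every $K(N)$ \cite[\S1 and Theorem~2.3]{BX}. So $J_A=J_X$, and likewise $J_{A^\vee}=J_{X'}$. The weight filtration gives $\tau_A=\tau_T+\tau_B+\tau_{T'}$, and $\tau_{T'}$ is invariant under $x\mapsto-x$. Now apply \eqref{eq:torus}.
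\end{proof}

\subsection{Local duality}
We need the following theorem of B\'egueri, Bester and Bertapelle, in the form proved by Suzuki \cite[Theorem~A and \S4]{Suz}.

\begin{theorem}\label{thm:duality}
Let $Z$ be an abelian variety over a finite extension $F$ of $K$. Regard $Z^\vee(F)$ as a pro-algebraic group over $k$. There is a canonical isomorphism of ind-algebraic groups
\[
H^1(F,Z)\cong\Ext^1(Z^\vee(F),\Q/\Z),
\]
functorial in $Z$ and compatible with automorphisms of the pair $(F,Z)$.
\end{theorem}

The isomorphism is defined by the cup product. Explicitly, let $k'/k$ be a perfect field and put $F'=F\mathbin{\widehat\otimes}_{W(k)}W(k')$. The extension attached to $\xi\in H^1(F,Z)$ has a fibre over each $y\in Z^\vee(F')$. Its class in $H^1(k',\Q/\Z)$ is, up to a universal sign, the residue of $\xi\cup y\in\operatorname{Br}(F')$. These classes determine the extension, as one sees by taking $y$ generic.

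\begin{lemma}\label{lem:duality}
Let $L/F$ be a finite Galois extension with group $\Gamma$. Theorem~\ref{thm:duality} induces a morphism $\widehat H^0(\Gamma,Z^\vee(L))^*\to H^1(\Gamma,Z(L))$ with finite kernel and cokernel.
\end{lemma}

\begin{proof}
By Hochschild--Serre, $H^1(\Gamma,Z(L))$ is the kernel of the map on $H^1(F,-)$ induced by $Z\to\Res_{L/F}Z$. The dual homomorphism is the norm. So this kernel is the kernel of the map on $\Ext^1(-,\Q/\Z)$ induced by the norm $Z^\vee(L)\to Z^\vee(F)$, whose cokernel is $\widehat H^0(\Gamma,Z^\vee(L))$. The kernel of the norm is the group of $F$-points of an abelian variety. Hence the kernel and the image of the norm have finitely many components, and $\operatorname{Hom}(-,\Q/\Z)$ is finite on both. The two long exact sequences for $\Ext$ give the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The main step is to show that $\cE_n(H_A)$ depends only on the part of the good reduction that is fixed by wild inertia.

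\begin{proposition}\label{prop:compare}
Let $E/K$ be a finite Galois extension with group $G$ and wild inertia subgroup $G_1$. Let $A_1,A_2$ be abelian $K$-varieties that extend to abelian schemes $\mathscr B_1,\mathscr B_2$ over $\cO_E$, with special fibres $B_1,B_2$. Suppose there are $G$-equivariant homomorphisms $\phi\colon B_1\to B_2$ and $\psi\colon B_2\to B_1$ such that both composites equal $c_0\sum_{\gamma\in G_1}\gamma$, for some integer $c_0\ge1$. Then $\cE_n(H_{A_1})=\cE_n(H_{A_2})$ for all $n$ prime to $p$.
\end{proposition}

We keep this notation until the proposition is proved.

\subsection{Congruent lattices}

\begin{lemma}\label{lem:lattice}
Let $m\ge1$ and let $q$ be a power of $p$. There is a cyclic $p$-group $\Gamma$ of order at least $q$ with the following property. Let $\Delta$ be a complex-valued function on $\Z[\Gamma]$-lattices that is additive in short exact sequences, and such that $\Delta(Y)$ depends only on the $\Gamma$-module $Y/p^m$. Then $\Delta(\Z[\Gamma/\Gamma^q])=q\,\Delta(\Z)$.
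\end{lemma}

\begin{proof}
Put $(f_1,s_1)=(t-1,qp^{m-1})$ and $(f_2,s_2)=(t^q-1,p^{m-1})$, so that $f_1^{s_1}\equiv f_2^{s_2}\pmod{p^m}$. Put $M=m(s_1+1)$. The element $t$ has $p$-power order in the finite rings $\Z[t]/(p^M,f_i^{s_i})$. So for a large cyclic $p$-group $\Gamma=\langle t\rangle$ we can write
\[
t^{|\Gamma|}-1=f_i^{s_i}h_i+p^Mu_i\qquad(i=1,2)
\]
in $\Z[t]$, with $h_i$ monic of degree $|\Gamma|-s_1>0$. It follows that $h_1\equiv h_2\pmod{p^m}$.

Fix $i$ and put $y_\nu=(f_i/p^m)^\nu\in\Q[\Gamma]$. Consider the elements $t^uy_\nu$ with $0\le\nu<s_i$ and $0\le u<\deg f_i$, together with the elements $t^uy_{s_i}$ with $0\le u<\deg h_i$. They form a basis of $\Q[\Gamma]$, and their $\Z$-span $Y_i$ contains $\Z[\Gamma]$. We have $f_iy_\nu=p^my_{\nu+1}$ and $h_iy_{s_i}=-p^{M-ms_i}u_i\in p^mY_i$. Hence $Y_i$ is $\Gamma$-stable, and
\[
Y_i/p^m\cong\bigl(\Z[t]/(p^m,f_i)\bigr)^{s_i}\oplus\Z[t]/(p^m,h_i).
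\]
Therefore $Y_1\oplus\Z[\Gamma/\Gamma^q]^{s_2}$ and $Y_2\oplus\Z^{s_1}$ are isomorphic modulo $p^m$.

It remains to see that $\Delta(Y_1)=\Delta(Y_2)$. Both are lattices in $\Q[\Gamma]$. So each has a filtration whose graded pieces are fractional ideals, one in each cyclotomic factor of $\Q[\Gamma]$. Two fractional ideals of the same field are isomorphic modulo $p^m$, and we are done.
\end{proof}

\subsection{An auxiliary extension}
Fix a cyclic $p$-group $\Gamma$. For a finite \'etale algebra $F_1$, we write $\cO_{F_1}$ for its maximal order.

\begin{lemma}\label{lem:aux}
There is an integer $s\ge1$ with the following property. For all large $d$ prime to $p$, the field $F=K(d)$ has a Galois extension $L$ with group $\Gamma$, and a free $\cO_F[\Gamma]$-submodule $\fn_0\subset\cO_L$ of rank one, such that
\[
\fn_0^2\subset\varpi_d\fn_0\qquad\text{and}\qquad\varpi_d^s\,\cO_{F_1\otimes_FL}\subset\cO_{F_1}\otimes_{\cO_F}\fn_0
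\]
for every finite \'etale $F$-algebra $F_1$.
\end{lemma}

\begin{proof}
Fix a $\Gamma$-extension of $k(\!(t)\!)$. For any given $u$, we have $\cO_F/\varpi_d^u\cong k[t]/t^u$ when $d$ is large. By Deligne \cite{Del}, such an isomorphism identifies the two absolute Galois groups modulo their $u$th upper ramification subgroups, together with the ramification filtrations. So for large $d$ there is a $\Gamma$-extension $L/F$ whose discriminant has valuation $\delta$ independent of $d$. Here valuations are normalised on $F$.

For $z\in\cO_L$, regard $\det(\gamma\gamma'z)_{\gamma,\gamma'\in\Gamma}$ as a polynomial in the coordinates of $z$ in an $\cO_F$-basis of $\cO_L$. It is obtained from the group determinant, which is homogeneous of degree $|\Gamma|$ and has a coefficient $\pm1$, by an integral linear substitution whose determinant has valuation $\delta/2$. So it has a coefficient of valuation at most $|\Gamma|\delta/2$. As $k$ is infinite, it also takes a value of valuation at most $|\Gamma|\delta/2$. For the corresponding $z$ we get $\varpi_d^{s_0}\cO_L\subset\cO_F[\Gamma]z$, with $s_0$ independent of $d$.

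Take $\fn_0=\varpi_d^{s_0+1}\cO_F[\Gamma]z$. The trace form gives $\varpi_d^\delta\cO_{F_1\otimes L}\subset\cO_{F_1}\otimes\cO_L$, so $s=2s_0+1+\delta$ works.
\end{proof}

Fix such data with $d\ge3s|G|$, and put $\fn=\varpi_d^s\fn_0$. We now apply the notation of Section~\ref{sec:prelim} over the base field $F$. Thus $N=p^r-1$, and $\Gamma\times\mu_N$ acts on $L(N)=L\otimes_FF(N)$.

Let $X$ be an abelian $F$-variety, and let $\mathscr X$ be its N\'eron model over $F(N)$, with formal group $\widehat{\mathscr X}$. The module $\fn_N=\cO_{F(N)}\otimes\fn$ is closed under multiplication. So the points of $\widehat{\mathscr X}$ with coordinates in $\fn_N$ form a subgroup of $X(L(N))$. Define
\[
M(X)=X(L(N))/\widehat{\mathscr X}(\fn_N).
\]
This is a perfect algebraic group with an action of $\Gamma\times\mu_N$, functorial in $X$. The filtration by the subgroups $\widehat{\mathscr X}(\varpi_{dN}^u\fn_N)$ has graded pieces $\Lie\mathscr X\otimes\varpi_{dN}^u\fn_N/\varpi_{dN}^{u+1}\fn_N$, which are free over $k[\Gamma]$. Hence $\widehat{\mathscr X}(\fn_N)\otimes Y$ is cohomologically trivial for every $\Z[\Gamma]$-lattice $Y$.

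The twist $X\otimes Y$ is an abelian $F$-variety with dual $X^\vee\otimes Y^\vee$. Applying Lemma~\ref{lem:duality} to it over $F(N)$ gives an isomorphism in $\mathcal C$,
\begin{equation}\label{eq:dual}
\widehat H^0(\Gamma,M(X^\vee)\otimes Y^\vee)^*\cong H^1(\Gamma,M(X)\otimes Y),
\end{equation}
which is natural in $X$ and $Y$. Put
\[
\chi_X(Y)=\dim_\theta H^0(\Gamma,M(X)\otimes Y)-\dim_{\bar\theta}H^0(\Gamma,M(X^\vee)\otimes Y^\vee).
\]

\begin{lemma}\label{lem:chi}
\leavevmode
\begin{enumerate}
\item The function $\chi_X$ is additive in short exact sequences of lattices.
\item Let $L'/F$ be the subextension of $L/F$ of degree $q$. As $r\to\infty$,
\[
\frac{2\pi\mathrm i n}N\bigl(\chi_X(\Z[\Gamma/\Gamma^q])-q\,\chi_X(\Z)\bigr)\longrightarrow\cE_n(H_{X_{L'}})-q\,\cE_n(H_X).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $0\to Y'\to Y\to Y''\to0$ be exact. The long exact sequences show that $\chi_X(Y')-\chi_X(Y)+\chi_X(Y'')$ equals
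\begin{multline*}
\dim_\theta\ker\bigl(H^1(M(X)\otimes Y')\to H^1(M(X)\otimes Y)\bigr)\\
-\dim_{\bar\theta}\coker\bigl(H^0(M(X^\vee)\otimes Y^\vee)\to H^0(M(X^\vee)\otimes Y'^\vee)\bigr).
\end{multline*}
Since $Y^\vee\to Y'^\vee$ is surjective, the cokernel is unchanged if $H^0$ is replaced by $\widehat H^0$. So the difference vanishes by \eqref{eq:dual}.

(b) By cohomological triviality, $H^0(\Gamma,M(X)\otimes\Z[\Gamma/\Gamma^q])=X(L'(N))/\widehat{\mathscr X}(\fn_N^{\Gamma^q})$. Replacing $\fn$ by $\varpi_d^u\fn$ does not change $\dim_\theta$ of this group, since the new graded pieces contain all weights equally often. For $u\gg0$ the denominator is the subgroup $\langle\varpi_d^u\Lambda\rangle$ of $(\Res_{L'/F}X)(F(N))$, where $\Lambda=\Lie\mathscr X\otimes_{\cO_F}\fn^{\Gamma^q}$. As $\fn^{\Gamma^q}$ is free of rank $q$ over $\cO_F$, equation \eqref{eq:balls} gives
\[
\dim_\theta H^0(\Gamma,M(X)\otimes\Z[\Gamma/\Gamma^q])=\vol_\theta(\Res_{L'/F}X)-q\,\ell_\theta(\Lie\mathscr X/\Lambda_0),
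\]
for any rational lattice $\Lambda_0\subset\Lie\mathscr X$. Subtract $q$ times the same formula for $q=1$, so that the last term cancels, and do the same for $X^\vee$ and $\bar\theta$. The claim follows from Lemma~\ref{lem:vol}, because $\cE_n(H_{\Res_{L'/F}X})=\cE_n(H_{X_{L'}})$ by Lemma~\ref{lem:jumps}(c) and \eqref{eq:E}.
\end{proof}

\subsection{Homomorphisms of special fibres}
The maps $\phi$ and $\psi$ need not lift to the generic fibres. They nevertheless act on the groups $M(A_i)$, compatibly with duality. Put $c=c_0|G_1||G|^2$. This integer does not depend on $\Gamma$, $d$ or $N$.

\begin{lemma}\label{lem:maps}
There are $\Gamma\times\mu_N$-equivariant morphisms
\[
\alpha\colon M(A_1)\to M(A_2),\qquad\alpha'\colon M(A_2^\vee)\to M(A_1^\vee),
\]
and equivariant morphisms $\beta,\beta'$ in the opposite directions, such that $\alpha\beta$, $\beta\alpha$, $\alpha'\beta'$ and $\beta'\alpha'$ all equal $c$. For every lattice $Y$, the map induced by $\alpha$ on $H^1$ corresponds under \eqref{eq:dual} to the transpose of the map induced by $\alpha'$ on $\widehat H^0$.
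\end{lemma}

\begin{proof}
Put $F_1=E\otimes_KF(N)$ and $\cO=\cO_{F_1\otimes_FL}$. Lemma~\ref{lem:aux} gives inclusions
\[
\mathfrak a:=\varpi_d^{2s}\cO\ \subset\ \mathfrak N:=\cO_{F_1}\otimes\fn\ \subset\ \mathfrak b:=\varpi_d^s\cO\ \subset\ \mathfrak N_0:=\cO_{F_1}\otimes\fn_0.
\]
Since $d\ge3s|G|$, a uniformiser $\varpi_E$ of $E$ lies in $\varpi_d^{3s}\cO$. In particular, $\cO/\mathfrak a$ is an algebra over $\cO_E/\varpi_E=k$.

We claim that $G_1$ acts trivially on $\cO/\mathfrak a$. Each factor of $\cO_{F_1}$ is $G_1$-stable and is generated over $\cO_E$ by a root $z$ of $\varpi_E$ of order prime to $p$. For $\gamma\in G_1$, the quotient $\gamma z/z$ is a principal unit and is a prime-to-$p$ root of $\gamma\varpi_E/\varpi_E\in1+\varpi_E\cO_E$. So it lies in $1+\varpi_E\cO_E$, and $G_1$ acts trivially on $\cO_{F_1}/\varpi_E$. As $\varpi_d^s\cO\subset\cO_{F_1}\otimes\cO_L$, we get $(\gamma-1)\varpi_d^s\cO\subset\varpi_E\cO\subset\varpi_d^{3s}\cO$. This proves the claim.

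\emph{Construction of the maps.} Let $R_i=\Res_{E/K}(A_{i,E})$. The group $G$ acts on $R_i$. The inclusion $\iota\colon A_i\to R_i$ and the norm $\nu\colon R_i\to A_i$ satisfy $\nu\iota=|G|$ and $\iota\nu=\sum_{\gamma\in G}\gamma$. The N\'eron model of $R_i$ over $F(N)$ is the Weil restriction of $\mathscr B_i\otimes\cO_{F_1}$. Therefore
\[
M(R_i)=\mathscr B_i(\cO)/\widehat{\mathscr B}_i(\mathfrak N)=B_i(\cO/\mathfrak a)/\widehat B_i(\mathfrak N/\mathfrak a).
\]
So $\phi$ and $\psi$ induce $G\times\Gamma\times\mu_N$-equivariant maps between $M(R_1)$ and $M(R_2)$. By the claim, $G_1$ acts on $M(R_i)$ only through its action on $B_i$. Hence both composites still equal $c_0\sum_{\gamma\in G_1}\gamma$. Put $\alpha=\nu\phi\iota$ and $\beta=\nu\psi\iota$. Since $\gamma\iota=\iota$ for all $\gamma\in G$,
\[
\beta\alpha=|G|\,\nu\psi\phi\iota=c_0|G||G_1|\,\nu\iota=c,
\]
and likewise $\alpha\beta=c$. Define $\alpha'=\nu\phi^\vee\iota$ and $\beta'=\nu\psi^\vee\iota$ in the same way.

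\emph{Compatibility with duality.} The maps $\iota$ and $\nu$ are homomorphisms of abelian varieties, and duality exchanges them. So it suffices to treat $\phi$ and $\phi^\vee$. We use the description following Theorem~\ref{thm:duality}. Extend the residue field to a perfect field $k'$, keeping the notation $\cO,\mathfrak b,\mathfrak N_0$.

Let $\xi_1$ be a $1$-cocycle of $\Gamma$ in $\mathscr B_1(\cO)\otimes Y$, and let $y_2\in(\mathscr B_2^\vee(\cO)\otimes Y^\vee)^\Gamma$. By cohomological triviality, $\phi\xi_1$ lifts to a cocycle $\xi_2$ in $\mathscr B_2(\cO)\otimes Y$, and $\phi^\vee y_2$ lifts to an element $y_1\in(\mathscr B_1^\vee(\cO)\otimes Y^\vee)^\Gamma$. Since $\mathfrak N\subset\mathfrak b$, we have
\[
\xi_2\equiv\phi\xi_1,\qquad y_1\equiv\phi^\vee y_2\pmod{\mathfrak b}.
\]
We must show that $\xi_1\cup y_1=\xi_2\cup y_2$.

By the Weil--Barsotti formula, $y_i$ defines an extension $\mathscr G_i$ of $\mathscr B_i\otimes Y$ by $\Gm$ over $\cO$. Such extensions have no nontrivial automorphisms, so $\mathscr G_i$ is canonically $\Gamma$-equivariant. Let $\eta_i\in H^2(\Gamma,\cO^\times)$ be the image of $\xi_i$ under the boundary map of
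\[
0\to\cO^\times\to\mathscr G_i(\cO)\to\mathscr B_i(\cO)\otimes Y\to0.
\]
By Shapiro's lemma, $\xi_i\cup y_i$ is the corestriction of the class that $\eta_i$ defines in $\operatorname{Br}(F_1)$. Modulo $\mathfrak b$, the extension $\mathscr G_1$ is equivariantly the pull-back of $\mathscr G_2$ along $\phi$. So $\eta_1$ and $\eta_2$ have the same image in $H^2(\Gamma,(\cO/\mathfrak b)^\times)$, and their difference comes from $H^2(\Gamma,1+\mathfrak b)$. The inclusion $1+\mathfrak b\subset\cO^\times$ factors through $1+\mathfrak N_0$, which is cohomologically trivial. Hence $\eta_1=\eta_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Choose $m\ge\max(1,v_p(c))$. Let $q$ be any power of $p$ and take $\Gamma$ from Lemma~\ref{lem:lattice}. Make the above constructions for a large $d$. We first show that $\Delta(Y)=\chi_{A_2}(Y)-\chi_{A_1}(Y)$ depends only on $Y/p^m$.

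Put $M_i=M(A_i)\otimes Y$ and $M_i'=M(A_i^\vee)\otimes Y^\vee$. Consider the complexes
\[
C_Y=[M_1\xrightarrow{\alpha}M_2],\qquad C'_Y=[M_2'\xrightarrow{\alpha'}M_1']
\]
of $\Gamma$-objects of $\mathcal C$, placed in degrees $0$ and $1$. Write $h^i$ for the weighted dimension of $H^i(\Gamma,-)$. Write $\rho^i$ for the weighted dimension of the image of the corestriction $H^i(\{1\},-)\to H^i(\Gamma,-)$. We use $\theta$ for unprimed objects and $\bar\theta$ for primed ones. By Lemma~\ref{lem:maps},
\[
\kappa:=\dim_\theta\ker H^1(\alpha)=\dim_{\bar\theta}\coker\widehat H^0(\alpha').
\]
The long exact sequence for $C_Y$ gives
\[
h^0(M_2)-h^0(M_1)=h^1(C_Y)-h^0(C_Y)-\kappa.
\]
The one for $C'_Y$ embeds $\coker H^0(\alpha')$ in $H^1(\Gamma,C'_Y)$. Under this embedding, the classes of norms from $M_1'$ form the image of the corestriction. The quotient by these classes is $\coker\widehat H^0(\alpha')$. Therefore
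\[
h^0(M_1')-h^0(M_2')=\kappa+\rho^1(C'_Y)-h^0(C'_Y).
\]
Adding the two equations gives
\begin{equation}\label{eq:Delta}
\Delta(Y)=h^1(C_Y)-h^0(C_Y)+\rho^1(C'_Y)-h^0(C'_Y).
\end{equation}
A multiple of $\beta$ by an element of $\Z_{(p)}$ is a null-homotopy of $p^m$ on $C_Y$. So the cone of $p^m$ on $C_Y$ splits:
\[
C_\Z\otimes^{\mathbf L}Y/p^m\cong C_Y\oplus C_Y[1].
\]
Up to quasi-isomorphism, the left side depends only on the $\Gamma$-module $Y/p^m$. Hence so do all sums $h^i(C_Y)+h^{i+1}(C_Y)$. Starting from $h^{-1}(C_Y)=0$, we see that so does each $h^i(C_Y)$. The same argument applies to $h^i(C'_Y)$ and $\rho^i(C'_Y)$, since $Y^\vee/p^m$ is the dual of $Y/p^m$. By \eqref{eq:Delta}, $\Delta(Y)$ depends only on $Y/p^m$.

By Lemma~\ref{lem:chi}(a) and Lemma~\ref{lem:lattice}, we get $\Delta(\Z[\Gamma/\Gamma^q])=q\Delta(\Z)$ for every $r$. Let $r\to\infty$ and put $H=H_{A_2}-H_{A_1}$, computed over $K$. Lemma~\ref{lem:chi}(b) and Lemma~\ref{lem:jumps}(b) give
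\[
q\,\cE_n(d_*H)=\cE_n(H_{A_{2,L'}})-\cE_n(H_{A_{1,L'}}).
\]
By \eqref{eq:E}, it follows that
\[
|\cE_n(d_*H)|\le4(\dim A_1+\dim A_2)/q
\]
for all large $d$ prime to $p$. By Dirichlet's approximation theorem, there is a sequence of integers $d\equiv1\pmod p$ tending to infinity along which $dx\to x$ for all $x$ in the support of $H$. The series defining $\cE_n$ converges uniformly, so the same bound holds for $|\cE_n(H)|$. As $q$ was arbitrary, $\cE_n(H)=0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that
\begin{equation}\label{eq:vanish}
\cE_n(H_A-\tau_A)=0\qquad\text{for all $n$ prime to $p$.}
\end{equation}
By Lemma~\ref{lem:reduce}(b), we may assume that $A$ has good reduction $B$ over a Galois extension $E$ with group $G$. Let $S_0\subset B$ be the image of $\sum_{\gamma\in G_1}\gamma$. The group $G/G_1=\mu_e$ acts on $S_0$, and $V_\ell S_0=(V_\ell A)^{I^w}$.

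Zarhin's trick, applied to a $\mu_e$-invariant polarisation of $S_0$, gives an invariant principal polarisation of $S=(S_0\times S_0^\vee)^4$. The deformation ring of this polarised variety is a power series ring over $W(k)$. Since $p\nmid e$, its variables can be chosen to be eigenvectors for $\mu_e$. Setting them to zero lifts $S$, together with its $\mu_e$-action, to an abelian scheme over $W(k)$, and hence over $\cO_K$. Twisting by $K(e)/K$ gives an abelian $K$-variety $A_1$ with good reduction over $K(e)$, whose special fibre is $S$ with the given action. By Lemma~\ref{lem:reduce}(a), $H_{A_1}=\tau_{A_1}=8\tau_A$.

Put $A_2=A^8$. Choose equivariant isogenies between $S$ and $S_0^8$ whose composites equal an integer $c_0$. Composing them with the inclusion $S_0^8\subset B^8$ and with $\sum_{\gamma\in G_1}\gamma\colon B^8\to S_0^8$ gives maps $\phi,\psi$ as in Proposition~\ref{prop:compare}. That proposition now gives \eqref{eq:vanish}.

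Next consider the absolutely summable function
\[
D_1=\sum_{m\ge0}p^{-m}(p^m)_*(H_A-\tau_A)
\]
on $\R/\Z$. By \eqref{eq:vanish}, its Fourier coefficients vanish at all integers prime to $p$. So $D_1$ is invariant under translation by $1/p$, and $D_1=p^*D$ for an absolutely summable function $D$. Then $H_A-\tau_A=D_1-p^{-1}p_*D_1=p^*D-D$. In other words,
\begin{equation}\label{eq:cob}
H_A(x)-\tau_A(x)=D(px)-D(x)\qquad(x\in\R/\Z).
\end{equation}

Given $x_0$, choose $x_1,x_2,\dots$ outside $\Z_{(p)}/\Z$ with $px_{i+1}=x_i$. This is possible because multiplication by $p$ is bijective on $\Z_{(p)}/\Z$. These points are not periodic under multiplication by $p$, so they are distinct, and $D(x_i)\to0$. Also $\tau_A(x_i)=0$ for $i\ge1$. Summing \eqref{eq:cob} gives
\[
D(x_0)=\sum_{i\ge1}H_A(x_i)\in\Z_{\ge0}.
\]
Being summable, $D$ is therefore an effective divisor. If $x$ is irrational, then $D(x)\le D(px)\le D(p^2x)\le\cdots$ by \eqref{eq:cob}, so $D(x)=0$.

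Thus $Q_A(t)=\prod_x(t-\e(x))^{D(x)}$ has only roots of unity as roots, and \eqref{eq:cob} is the required identity. Uniqueness holds because a rational function $R$ with $R(t^p)=R(t)$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By \eqref{eq:cob}, the jumps are rational. Summing \eqref{eq:cob} over an orbit of multiplication by $p$ in $\Z_{(p)}/\Z$ shows that $H_A$ and $\tau_A$ have the same degree on that orbit. Since $\tau_A$ is constant on the orbit, this proves the last assertion. It also shows that exactly $\deg\tau_A$ of the $2g$ jumps of $A$ and $A^\vee$ lie in $\Z_{(p)}$.

Choose $e$ prime to $p$ such that $\sigma^e$ is unipotent on $(V_\ell A)^{I^w}$. The abelian and toric ranks of the special fibre of $\mathscr A_e$ then add up to $w=\frac12\deg\tau_A$. The base change map from this special fibre to that of $\mathscr A_{eN}$ is injective on prime-to-$p$ torsion, and its image is fixed by $\mu_N$. So the fixed locus of $\mu_N$ has dimension at least $w$, and at least $w$ of the $c_i(eN)$ are divisible by $N$. By \eqref{eq:floor}, at least $w$ indices satisfy $j_i=c_i(e)/e$. The same holds for $A^\vee$. By the count above, every $j_i\in\Z_{(p)}$ equals $c_i(e)/e$, and hence equals $c_i(eN)/(eN)$ for all $N$.

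By \eqref{eq:floor}, this excludes $j_i=(c_i(N)+1)/N$. Thus $c_i(N)=\lfloor Nj_i\rfloor$, and $N=1$ gives $j_i<1$. A primitive element $\omega$ of $\Lie(\mathscr A_1)^\vee$ satisfies $0\ge\vcan(\omega)\ge-j_g>-1$. Together with Lemma~\ref{lem:jumps}(a), this gives the assertions about $\vcan$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:den}(a)]
Taking degrees in \eqref{eq:cob} gives $2g=\deg\tau_A+(p-1)\deg D$. Let $x$ be a jump with denominator $p^am$. If $a=0$, then $\e(x)$ is a root of $P_A^{\tame}$, so $\varphi(m)\le2g$.

Let $a\ge1$. Then $D(px)\ge H_A(x)>0$. Moreover $D(py)\ge D(y)$ whenever $\tau_A(y)=0$. So $D$ is positive at the $a$ distinct points $px,\dots,p^ax$. If $P_A^{\tame}$ has a root of order $m$, then $\deg\tau_A\ge\varphi(m)$, and the first inequality follows. Otherwise $D$ is positive on the whole forward orbit of $px$. This orbit has $a-1+f$ points, which gives the second inequality.

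In the first case $p^am\le mp^{-\varphi(m)/(p-1)}\,p^{2g/(p-1)}$, and $mp^{-\varphi(m)/(p-1)}$ is bounded in $m$. In the second case $m$ divides $p^f-1$, so $p^am<p^{a+f}\le p^{1+2g/(p-1)}$.
\end{proof}

\section{Jumps for twists of supersingular abelian varieties}\label{sec:ex}

We now construct abelian varieties with large denominators. The computation is an estimate for the norm map of a formal group, in the style of Hazewinkel's one-dimensional estimates \cite{Haz}.

\subsection{The varieties}
Let $K=k(\!(\varpi)\!)$, with valuation $v$ normalised by $v(\varpi)=1$. Let $L/K$ be given by $z^p-z=\varpi^{-1}$, and put $\epsilon=(p-1)/p$. For $N$ prime to $p$ and $\rho\in\frac1{pN}\Z$, we have
\begin{equation}\label{eq:trace}
\Tr\bigl(L(N)_{v\ge\rho}\bigr)=K(N)_{v\ge\rho+\epsilon}
\end{equation}
by \cite[V, \S3, Lemma~4]{Ser79}.

Choose integers $h_i\ge1$, indexed by $i\in\Z/b$, with sum $2b$. Consider the Dieudonn\'e module with generators $e_i$ and relations $\mathsf Ve_i=\mathsf F^{h_i-1}e_{i+1}$. It is free of rank $2b$ over $W(k)$, and $\mathsf F^{2b}e_i=p^be_i$. So it has slope $1/2$, and it is the contravariant Dieudonn\'e module of a supersingular abelian $k$-variety $B$ of dimension $b$. Let
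\[
A=\ker\bigl(\nu\colon\Res_{L/K}B_L\to B_K\bigr)
\]
be the kernel of the norm. It is an abelian variety of dimension $(p-1)b$.

The cyclic system $r_i+\epsilon=p^{h_i}r_{i+1}$ has a unique solution $(r_i)$. It is positive, and
\begin{equation}\label{eq:r0}
r_0=\frac{(p-1)\Sigma}{p(p^{2b}-1)},\qquad\Sigma=\sum_{i=0}^{b-1}p^{h_0+\dots+h_{i-1}}.
\end{equation}

\begin{proposition}\label{prop:ex}
The abelian variety $A$ has a jump congruent to $-r_0$ modulo $\Z$.
\end{proposition}

\begin{proof}
By \cite[Chapter~III]{Fon}, a point of the formal group $\widehat B$ is a tuple of Witt covectors $X_i=(\dots,X_{i,-1},X_{i,0})$ with $\mathsf VX_i=\mathsf F^{h_i-1}X_{i+1}$. So the $x_i=X_{i,0}$ are coordinates on $\widehat B$, and
\[
X_{i,-u}=x_{i+u}^{\,p^{h_i+\dots+h_{i+u-1}-u}}.
\]
The last component of a sum of covectors is isobaric of weight $1$, when the component of index $-u$ has weight $p^{-u}$.

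Apply this to the sum of the Galois conjugates of $X_i$. The terms involving the conjugates of $x_i=X_{i,0}$ add up to $\Tr(x_i)$. The terms involving only the conjugates $y_1,\dots,y_p$ of $y=X_{i,-1}$ come from the integral polynomial $\frac1p\bigl(\sum y_u^p-(\sum y_u)^p\bigr)$. They add up to $\Nm(y)$ plus the trace of a form of degree $p$ in the $y_u$. Every other term involves a component of index at most $-2$ and none of index $0$.

Suppose that $v(x_i)\ge\lambda r_i$ for all $i$, where $\lambda>0$. Then $v(X_{i,-u})\ge\lambda p^{-u}w_u$, where $w_u=p^{h_i+\dots+h_{i+u-1}}r_{i+u}$. The sequence $(w_u)$ is strictly increasing, with $w_0=r_i$ and $w_1=r_i+\epsilon$. With \eqref{eq:trace} we obtain
\begin{equation}\label{eq:norm}
\nu(x)_i=\Tr(x_i)+\Nm(x_{i+1})^{p^{h_i-1}}+\bigl(\text{terms of valuation}>\lambda(r_i+\epsilon)\bigr).
\end{equation}

Let $N$ be prime to $p$ and divisible by $p^{2b}-1$, and let $x\in A(K(N))\subset B(L(N))$. The reduction of $x$ is killed by $p$. As $B$ is supersingular, $x$ lies in $\widehat B$. Suppose that $\lambda=\min_iv(x_i)/r_i$ is less than $1$, with the minimum attained at the index $i+1$. The middle term of \eqref{eq:norm} then has valuation exactly $\lambda(r_i+\epsilon)$, while $v(\Tr x_i)\ge\lambda r_i+\epsilon$ is larger. This contradicts $\nu(x)=0$. Hence $v(x_i)\ge r_i$ for all $i$.

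We have $r_i\in\frac1{pN}\Z$ and $r_i+\epsilon\in\frac1N\Z$. Let $\mathscr P$ and $\mathscr Q$ be the formal affine spaces over $\cO_{K(N)}$ attached to the lattices
\[
\bigoplus_iL(N)_{v\ge r_i}\qquad\text{and}\qquad\bigoplus_iK(N)_{v\ge r_i+\epsilon}.
\]
The above estimates with $\lambda=1$ hold coefficientwise in coordinates on $\mathscr P$. They show that $\mathscr P$ is a group and that $\nu$ defines a morphism $\mathscr P\to\mathscr Q$. The differential of $\Nm$ at $x$ is $\dot x\mapsto\Tr(\dot x\Nm(x)/x)$. It gains $\epsilon$ in valuation by \eqref{eq:trace}, so it contributes nothing on the special fibre. Thus the differential of $\nu$ on the special fibre is the componentwise trace, which is surjective by \eqref{eq:trace}.

The kernel of $\nu$ on $\mathscr P$ is therefore a smooth formal group scheme. Its generic fibre is an open subgroup of the analytification of $A_{K(N)}$ that contains all of $A(K(N))$. By \cite{BS}, such a group scheme is the formal completion of the N\'eron model. Hence
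\[
\Lie\mathscr A_N=\bigoplus_i\{x\in L(N):\ \Tr x=0,\ v(x)\ge r_i\}.
\]
Since $\Tr(1)=0$, the element $\varpi_N^{\lceil Nr_0\rceil}$ is a primitive vector of the summand with $i=0$. It has weight $\lceil Nr_0\rceil$. So one of the $c_i(N)$ is congruent to $-\lceil Nr_0\rceil$ modulo $N$. Now let $N\to\infty$.
\end{proof}

\subsection{Large denominators}

\begin{proof}[Proof of Theorem~\ref{thm:den}(b)]
Take $(h_0,\dots,h_{b-1})=(1,\dots,1,b+1)$. Then $(p-1)\Sigma=p^b-1$, and \eqref{eq:r0} gives $r_0=1/(p(p^b+1))$. The order of $p$ modulo $p^b+1$ is $2b$. So $a=1$ and $(p-1)f=2g$.

For $b\ge2$, take instead $(h_0,\dots,h_{b-1})=(1,\dots,1,2,b)$. Then
\[
(p-1)\Sigma=p^{b-1}(p^2-p+1)-1.
\]
Any common divisor of this number and $p^{2b}-1$ divides
\[
(p^2-p+1)^2-p^2=(p-1)^2(p^2+1)\le p^4-1.
\]
So the denominator of $r_0$ is at least $p(p^{2b}-1)/(p^4-1)\ge p^{2b-3}$.

Finally, for any $g\ge2(p-1)$, take $b=\lfloor g/(p-1)\rfloor$ and multiply $A$ by a variety with good reduction of the missing dimension. This gives a denominator greater than $p^{2g/(p-1)-5}$ in dimension $g$, which matches the upper bound in (a) up to a factor depending only on $p$.
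\end{proof}

\begin{thebibliography}{HN11b}
\bibitem[B\'eg80]{Beg} L.~B\'egueri, \emph{Dualit\'e sur un corps local \`a corps r\'esiduel alg\'ebriquement clos}, M\'em. Soc. Math. France 4 (1980).
\bibitem[BS95]{BS} S.~Bosch and K.~Schl\"oter, \emph{N\'eron models in the setting of formal and rigid geometry}, Math. Ann. 301 (1995).
\bibitem[BX96]{BX} S.~Bosch and X.~Xarles, \emph{Component groups of N\'eron models via rigid uniformization}, Math. Ann. 306 (1996).
\bibitem[Del84]{Del} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[Edi92]{Edi} B.~Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. 81 (1992).
\bibitem[EHN15]{EHN} D.~Eriksson, L.~H.~Halle and J.~Nicaise, \emph{A logarithmic interpretation of Edixhoven's jumps for Jacobians}, Adv. Math. 279 (2015).
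\bibitem[Fon77]{Fon} J.-M.~Fontaine, \emph{Groupes $p$-divisibles sur les corps locaux}, Ast\'erisque 47--48 (1977).
\bibitem[Haz74]{Haz} M.~Hazewinkel, \emph{On norm maps for one dimensional formal groups I}, J. Algebra 32 (1974).
\bibitem[HN11a]{HNa} L.~H.~Halle and J.~Nicaise, \emph{Motivic zeta functions of abelian varieties, and the monodromy conjecture}, Adv. Math. 227 (2011).
\bibitem[HN11b]{HNb} L.~H.~Halle and J.~Nicaise, \emph{Jumps and monodromy of abelian varieties}, Doc. Math. 16 (2011).
\bibitem[HN16]{HN16} L.~H.~Halle and J.~Nicaise, \emph{N\'eron models and base change}, Lecture Notes in Math. 2156, Springer, 2016.
\bibitem[KMW23]{KMW} E.~Kaya, M.~Maex and A.~Waeterschoot, \emph{Jumps of Jacobians via orthogonal canonical forms}, arXiv:2308.10241.
\bibitem[LLR04]{LLR} Q.~Liu, D.~Lorenzini and M.~Raynaud, \emph{N\'eron models, Lie algebras, and reduction of curves of genus one}, Invent. Math. 157 (2004).
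\bibitem[Ove17]{Ove} O.~Overkamp, \emph{Jumps and motivic invariants of semiabelian Jacobians}, arXiv:1710.06663.
\bibitem[OS23]{OS} O.~Overkamp and T.~Suzuki, \emph{Chai's conjectures on base change conductors}, arXiv:2310.01289.
\bibitem[OV26]{OV} O.~Overkamp and I.~Vanni, \emph{Unirational algebraic groups and tame ramification}, arXiv:2604.18436.
\bibitem[Rib76]{Rib} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. 34 (1976).
\bibitem[Ser60]{Ser60} J.-P.~Serre, \emph{Groupes proalg\'ebriques}, Publ. Math. IH\'ES 7 (1960).
\bibitem[Ser79]{Ser79} J.-P.~Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer, 1979.
\bibitem[Suz20]{Suz} T.~Suzuki, \emph{Grothendieck's pairing on N\'eron component groups: Galois descent from the semistable case}, Kyoto J. Math. 60 (2020); arXiv:1410.3046.
\bibitem[Swa63]{Swa} R.~G.~Swan, \emph{The Grothendieck ring of a finite group}, Topology 2 (1963).
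\end{thebibliography}

\end{document}
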